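\documentclass[11pt]{article}
\usepackage[a4paper,margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[hidelinks]{hyperref}
\usepackage{booktabs,array}

\newtheorem*{restatedinner}{\restatedname}
\newenvironment{restated}[2]{\def\restatedname{#1~\ref{#2}}\begin{restatedinner}}{\end{restatedinner}}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\fp}{\mathfrak{p}}

\title{\bfseries Optimal Exponents for Double-Error-Correcting Codes\\ and for $G$-Invariant Packings of Girth Five}
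\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $q\ge 2$ be a fixed integer. By the sphere-packing bound, a $q$-ary code
of length $n$ and minimum distance five has $O(q^n/n^2)$ codewords. We
construct such codes with $q^n/n^{2+o(1)}$ codewords, for every $q$ and all
lengths. For $q\ge 5$, the best earlier exponent known to us is $7/3$. The
codes can be chosen invariant under any prescribed semiregular group. We also
show that the Johnson bound for $q$-ary constant-weight codes of distance five
has the correct exponent, uniformly in the weight. For every block size $k$,
we construct $2$-$(v,k,1)$ packings of girth five with $v^{3/2-o(1)}$ blocks.
This exponent is optimal and was known for $k\le 6$. These results come from
one theorem: there is a set of $N^{1/(m-2)-o(1)}$ integers in $[0,N)$ with no
nontrivial solution to any translation-invariant linear equation that has $m$
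variables and bounded coefficients. The proof combines the moment curve over a
prime field with Behrend's construction in a number field. A separate short
argument answers a question of Chee on the $G$-invariant Erd\H{o}s--Hanani
theorem.
\end{abstract}

\section{Introduction}\label{sec:introduction}

A \emph{$q$-ary code} of length $n$ is a set $\cC\subseteq\{0,\dots,q-1\}^n$.
It has \emph{minimum distance} at least $d$ if any two of its words differ in
at least $d$ coordinates. Let $A_q(n,d)$ be the largest size of such a code.
For constant $q$ and $d$, put
\[
 \rho(q,d)=\limsup_{n\to\infty}\frac{\log\bigl(q^n/A_q(n,d)\bigr)}{\log n}.
\]
The \emph{sphere-packing bound} gives
\begin{equation}\label{eq:hamming}
 A_q(n,d)=O\bigl(q^n/n^{\lfloor(d-1)/2\rfloor}\bigr),
 \qquad\text{and so}\qquad
 \rho(q,d)\ge\lfloor(d-1)/2\rfloor .
\end{equation}
For $q=2$, the BCH codes \cite{BCH} show that the exponent in
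\eqref{eq:hamming} is correct for every $d$. For larger alphabets, much less is
known, even for codes that correct two errors. BCH codes give $\rho(3,5)=2$,
and the codes of Dumer and Zinoviev \cite{DumerZinoviev} give $\rho(4,5)=2$.
For $q\ge 5$, BCH codes give only $\rho(q,5)\le 3$. Dumer \cite{Dumer} proved in
1995 that $\rho(q,5)\le 7/3$ and $\rho(q,6)\le 3$. Yekhanin and Dumer
\cite{YekhaninDumer} proved that $\rho(q,d)\le d-3+1/(d-2)$. To our knowledge,
it has remained open whether $\rho(q,5)=2$ for every $q$.

The same question arises for constant-weight codes. The \emph{weight} of a word
is its number of nonzero entries. Let $A_q(n,d,w)$ be the largest size of a
$q$-ary code of length $n$ and minimum distance at least $d$ whose words all
have weight $w$. For $d=5$, the \emph{Johnson bound}, without integer parts, is
\begin{equation}\label{eq:johnson}
 A_q(n,5,w)\le(q-1)^{w-2}\binom{n}{w-2}\Big/\binom{w}{2}.
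\end{equation}
For constant $w$, bounds of this kind are asymptotically attained. The binary
case is the Erd\H{o}s--Hanani conjecture, proved by R\"odl \cite{Rodl}. Liu and
Shangguan \cite{LiuShangguan} treated all $q$ and all odd distances. Chee
\cite{Chee} recently proved a $G$-invariant form of the Erd\H{o}s--Hanani
theorem, and deduced that binary cyclic and quasi-cyclic codes attain the
Johnson bound asymptotically. These proofs use matchings in hypergraphs with
edges of bounded size, and they assume that $w$ is constant. For unrestricted
$w$, Graham and Sloane \cite{GrahamSloane} obtained the correct order of
magnitude for $q=2$. For $q\ge 5$ and weights proportional to $n$, the exponent
lies in the same gap as $\rho(q,5)$.

There is a parallel problem for packings. A \emph{$2$-$(v,k,1)$ packing} is a
family of $k$-subsets of a $v$-set, called \emph{blocks}, no two of which share
two points. A \emph{cycle of length $\ell$} consists of distinct points
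$P_1,\dots,P_\ell$ and distinct blocks $B_1,\dots,B_\ell$ with
$P_s,P_{s+1}\in B_s$, where indices are taken modulo $\ell$. We say that a
family of blocks has \emph{girth five} if it has no cycle of length $2$, $3$ or
$4$. Such a family is a packing with $O(v^{3/2})$ blocks. Lazebnik and
Verstra\"ete \cite{LazebnikVerstraete} attained this order for $k=3$. It was
asserted in \cite{TimmonsVerstraete} that a method of Ruzsa \cite{Ruzsa} gives
$v^{3/2-o(1)}$ blocks for every $k$. Haymaker, Tait and Timmons \cite{HTT}
identified an obstacle to that argument and overcame it for $k\in\{4,5,6\}$.
For general $k$, they obtained a smaller exponent from error-correcting codes.

We determine the exponent in each of these problems. We prove that
\[
 A_q(n,5)=q^n/n^{2+o(1)},\qquad\text{for every } q\ge 2,
\]
and, more generally, that $\rho(q,d)\le d-3$ for all $d\ge 4$
(Theorem~\ref{thm:codes}). The same bounds hold for codes that are invariant
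under a prescribed semiregular group (Theorem~\ref{thm:invariant}). The bound
\eqref{eq:johnson} is attained up to a factor $n^{o(1)}$ for all $w\le n/2$,
and we find the exponent for larger weights as well (Corollary~\ref{cor:cw}).
For every $k$, we construct packings of girth five with $v^{3/2-o(1)}$ blocks.
These packings can be chosen group divisible and invariant under a cyclic
group, as in the setting of \cite[Theorem~19]{Chee} (Theorem~\ref{thm:girth}).

The constructions need a large set of integers that avoids many linear
equations at once. Our starting point is the method of Ruzsa \cite{Ruzsa} for a
single equation $c_1a_1+\dots+c_4a_4=0$ with $c_1+\dots+c_4=0$. He uses the
parabola $\{(x,x^2):x\in\FF_p\}$. If $c_1c_2c_3c_4$ is a quadratic nonresidue
modulo $p$, then the parabola has only trivial solutions. If $c_1c_2c_3c_4$ is
the square of an integer, then the solutions are removed by restricting $x$ to
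a set of Behrend's type \cite{Behrend}. The obstacle for several equations is
that a product of two nonresidues is a residue. Hence, in general, no prime
makes all the nonsquare products nonresidues.

We impose no residue conditions. On the moment curve of degree $m-2$, the
solutions to equations with $m$ variables and bounded coefficients have only
finitely many shapes, up to affine maps of the parameter. These shapes are
defined over one number field. We write $\FF_p$ as a quotient of the ring of
integers of this field, and we carry out Behrend's construction in that ring,
with a Hermitian sphere. A shape can survive only if its points lie on a circle
in $\CC$. Since the coefficients of the equation are real, complex conjugation
shows that this never happens.

Several ingredients have earlier sources. Yekhanin and Dumer
\cite{YekhaninDumer} also use $d-3$ power sums to make the error locations
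rigid. They then remove the remaining solutions with a norm equation, which
costs $1/(d-2)$ in the exponent. The use of spheres to avoid nonspherical
patterns is familiar from Euclidean Ramsey theory \cite{EuclideanRamsey}. The
passage from sets of integers to codes follows \cite{GrahamSloane}, and the
passage to packings follows \cite{LazebnikVerstraete,TimmonsVerstraete}.

\section{Independent Sets and Main Results}\label{sec:main}

Logarithms are natural unless a base is shown. The letter $C$ denotes a
positive constant that depends only on the parameters fixed in the statement at
hand. Its value may change from one occurrence to the next.

\begin{definition}
Let $m$ and $L$ be positive integers. A subset $A$ of an abelian group is
\emph{$(m,L)$-independent} if the equations
\begin{equation}\label{eq:relation}
 c_1+\dots+c_\ell=0,\qquad c_1a_1+\dots+c_\ell a_\ell=0
\end{equation}
have no solution in which $1\le\ell\le m$, the elements $a_1,\dots,a_\ell$ of
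$A$ are distinct, and $c_1,\dots,c_\ell$ are integers with $0<|c_s|\le L$.
\end{definition}

A greedy choice gives an $(m,L)$-independent subset of $\{0,\dots,N-1\}$ whose
size has order $N^{1/(m-1)}$. Our main tool improves the exponent.

\begin{theorem}[Independent sets]\label{thm:sets}
Let $m\ge 3$ and $L\ge 1$ be integers. For every integer $N\ge 1$, there is an
$(m,L)$-independent set $A\subseteq\{0,\dots,N-1\}$ with
\[
 |A|\ \ge\ N^{1/(m-2)}\,e^{-C\sqrt{\log N}}.
\]
\end{theorem}

The case $m=3$ is given by Behrend's construction. The nonzero differences of
a $(4,2)$-independent set are distinct, so such a set has $O(\sqrt N)$
elements. Hence the exponent in Theorem~\ref{thm:sets} is optimal for $m=4$ and
$L\ge 2$.

\begin{theorem}[Codes of constant distance]\label{thm:codes}
Let $q\ge 2$ and $d\ge 4$ be integers. For every $n\ge 2$, the set
$\{0,\dots,q-1\}^n$ can be partitioned into at most $n^{d-3}e^{C\sqrt{\log n}}$
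codes of minimum distance at least $d$. Consequently,
\[
 \rho(q,d)\le d-3\qquad\text{and}\qquad\rho(q,5)=2 .
\]
\end{theorem}

Let $G$ be a group of permutations of the $n$ coordinates. It acts on words by
$(gx)_{gj}=x_j$. The group is \emph{semiregular} if only its identity $1$ has a
fixed coordinate. In that case $|G|\le n$, and at most one element of $G$ takes
a given coordinate to another given coordinate. As in \cite{Chee}, we call a
$G$-invariant code \emph{free} if all its orbits have size $|G|$. Let
$A_q^G(n,d)$ be the largest size of a free $G$-invariant $q$-ary code of length
$n$ and minimum distance at least $d$.

\begin{theorem}[Semiregular groups]\label{thm:invariant}
Let $q\ge 2$ and $d\ge 4$ be integers. For all sufficiently large $n$ and every
semiregular group $G$ on $n$ coordinates,
\[
 A_q^G(n,d)\ \ge\ q^n\,n^{-(d-3)}\,e^{-C\sqrt{\log n}}.
\]
In particular, $A_q^G(n,5)=q^n/n^{2+o(1)}$, uniformly in $G$.
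\end{theorem}

Theorem~\ref{thm:invariant} covers cyclic codes and quasi-cyclic codes of every
index. The codes are not required to be linear.

We turn to packings. Let $\cB$ be a $2$-$(v,k,1)$ packing of girth five, and
let $r_P$ be the number of blocks through a point $P$. The incidence graph of
points and blocks has no cycle of length less than ten. Hence two points are
joined by at most one path of length four in this graph, and so
\begin{equation}\label{eq:paths}
 (k-1)^2\sum_P r_P(r_P-1)\le v(v-1).
\end{equation}
The mean of the numbers $r_P$ is $k|\cB|/v$. By convexity, \eqref{eq:paths}
gives
\begin{equation}\label{eq:girth-upper}
 |\cB|\le\frac{v^{3/2}}{k(k-1)}+\frac{v}{k}.
\end{equation}
Let $V=\ZZ_\Lambda\times\ZZ_T$, and let $\ZZ_T$ act on $V$ by addition in the
second coordinate. A packing on $V$ is \emph{group divisible} if the points of
each block have distinct first coordinates.

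\begin{theorem}[$\ZZ_T$-invariant packings of girth five]\label{thm:girth}
Let $k\ge 3$ be an integer. For all $\Lambda\ge k$ and $T\ge 1$, with
$v=\Lambda T$, there is a $\ZZ_T$-invariant group divisible $2$-$(v,k,1)$
packing of girth five on $V$ with at least
\[
 v^{3/2}\,e^{-C\sqrt{\log v}}
\]
blocks.
\end{theorem}

\section{Configurations over Number Fields}\label{sec:configurations}

Throughout this section, $m\ge 3$ and $L\ge 1$ are fixed. A \emph{coefficient
vector} is a vector $c\in\ZZ^m$ with $0<|c_s|\le L$ for all $s$, and with
$c_1+\dots+c_m=0$. There are finitely many coefficient vectors.

\begin{definition}
Let $F$ be a field. A \emph{configuration} in $F$ is a tuple
$(x_1,\dots,x_m)$ of distinct elements of $F$ such that, for some coefficient
vector $c$,
\begin{equation}\label{eq:moments}
 \sum_{s=1}^{m}c_sx_s^{\,j}=0,\qquad\text{for } 0\le j\le m-2.
\end{equation}
The configuration is \emph{normalised} if $x_1=0$ and $x_2=1$.
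\end{definition}

Here $0^0=1$. By the binomial theorem, \eqref{eq:moments} is preserved when a
map $x\mapsto ax+b$ with $a\ne 0$ is applied to all entries. In particular, if
$(x_s)$ is a configuration, then $\bigl((x_s-x_1)/(x_2-x_1)\bigr)$ is a
normalised configuration. Let $\Theta$ be the set of normalised configurations
in $\CC$.

\begin{example}
Let $m=4$ and $L\ge 3$. For $c=(1,3,-2,-2)$, the last two entries of a
normalised configuration in $\CC$ are $(3\pm\sqrt3)/4$. The four points are
collinear. For $c=(-3,1,1,1)$, the last two entries are $e^{\pm 2\pi i/3}$. The
four points form an equilateral triangle with its centre. In neither case do
they lie on a circle.
\end{example}

\begin{lemma}\label{lem:finite}
The set $\Theta$ is finite, and the entries of its members are algebraic
numbers.
\end{lemma}

\begin{proof}
Fix $c$, and put $x_1=0$ and $x_2=1$. The equations \eqref{eq:moments} with
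$1\le j\le m-2$ define an algebraic set $Z\subseteq\CC^{m-2}$ in the variables
$x_3,\dots,x_m$. Their Jacobian matrix has entries $jc_sx_s^{j-1}$. Its
determinant is
\[
 (m-2)!\;c_3\cdots c_m\prod_{3\le s<s'\le m}(x_{s'}-x_s),
\]
which is nonzero at every configuration. By the inverse function theorem, each
normalised configuration for $c$ is an isolated point of $Z$. The isolated
points of $Z$ are its irreducible components of dimension zero, so there are
finitely many of them. Hence $\Theta$ is finite. Every field automorphism of
$\CC$ permutes $\Theta$. A transcendental number has infinitely many images
under these automorphisms, so all entries are algebraic.
\end{proof}

The next lemma uses the fact that the coefficients are real. A circle means a
set $\{x\in\CC:|x-\zeta|=R\}$ with $R>0$. Lines are not circles.

\begin{lemma}\label{lem:circle}
The entries of a configuration in $\CC$ do not lie on a circle.
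\end{lemma}

\begin{proof}
Suppose that they do. After an affine map, we have $|x_s|=1$ for all $s$. Since
$m\ge 3$, the equations \eqref{eq:moments} include $\sum_sc_sx_s=0$. Its
complex conjugate is $\sum_sc_sx_s^{-1}=0$. Together with \eqref{eq:moments},
this gives
\[
 \sum_{s=1}^{m}\bigl(c_sx_s^{-1}\bigr)x_s^{\,j}=0,\qquad\text{for } 0\le j\le m-1.
\]
The Vandermonde matrix of $x_1,\dots,x_m$ is invertible. Hence $c=0$, which is
a contradiction.
\end{proof}

By Lemma~\ref{lem:finite}, there is a number field $K\subseteq\CC$ that
contains all entries of all members of $\Theta$. Let $r$ be its degree and let
$\cO$ be its ring of integers. Choose a positive integer $h$ such that
$h\theta_s\in\cO$ for all $\theta\in\Theta$ and all $s$. These choices depend
only on $m$ and $L$. Prime ideals are understood to be nonzero. Reduction
modulo a prime ideal of large norm creates no new configurations.

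\begin{lemma}\label{lem:reduction}
For all but finitely many prime ideals $\fp$ of $\cO$, the following holds.
For every normalised configuration $x$ in the field $\cO/\fp$, there is
$\theta\in\Theta$ such that $hx_s$ is the residue of $h\theta_s$ modulo $\fp$,
for all $s$.
\end{lemma}

\begin{proof}
Fix a coefficient vector $c$. Put $X_1=0$ and $X_2=1$, and let
$X_3,\dots,X_m,Y$ be indeterminates. Consider the polynomials
\begin{equation}\label{eq:generators}
 \sum_{s=1}^{m}c_sX_s^{\,j}\quad(1\le j\le m-2),
 \qquad 1-Y\prod_{s<s'}(X_s-X_{s'}).
\end{equation}
At each common complex zero of these polynomials, $(X_1,\dots,X_m)$ takes a
value in $\Theta$. For a map $\sigma\colon\Theta\to\{3,\dots,m\}$, put
\[
 f_\sigma=\prod_{\theta\in\Theta}
 \bigl(hX_{\sigma(\theta)}-h\theta_{\sigma(\theta)}\bigr),
\]
where an empty product is $1$. Then $f_\sigma$ vanishes at every common complex
zero of \eqref{eq:generators}. By Hilbert's Nullstellensatz, a power of
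$f_\sigma$ lies in the ideal of $K[X_3,\dots,X_m,Y]$ generated by
\eqref{eq:generators}. There are finitely many pairs $(c,\sigma)$. Hence there
are positive integers $H$ and $e$ such that, for every pair $(c,\sigma)$, the
polynomial $Hf_\sigma^{\,e}$ lies in the ideal of $\cO[X_3,\dots,X_m,Y]$
generated by \eqref{eq:generators}.

Only finitely many prime ideals contain $H$. Let $\fp$ be any other prime
ideal, and let $x$ be a normalised configuration in $\cO/\fp$ with coefficient
vector $c$. Its entries are distinct, so $x$ extends to a common zero of
\eqref{eq:generators} in $\cO/\fp$. Therefore $f_\sigma(x)=0$ for all $\sigma$.
Suppose that the conclusion fails. Then, for each $\theta\in\Theta$, there is
an index $\sigma(\theta)\ge 3$ at which $hx$ differs from the residue of
$h\theta$. For this map $\sigma$, we have $f_\sigma(x)\ne 0$, which is a
contradiction.
\end{proof}

Fix a $\ZZ$-basis $\omega_1,\dots,\omega_r$ of $\cO$. For
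$\xi=\sum_iu_i\omega_i\in\cO$, put $\|\xi\|=\max_i|u_i|$. For
$\theta\in\Theta$ and $1\le s\le m$, define a $\ZZ$-linear map
$\Delta_{\theta,s}\colon\cO^3\to\cO$ by
\[
 \Delta_{\theta,s}(x,y,z)=h(z-x)-h\theta_s(y-x).
\]
There are finitely many such maps, so there is an integer $\kappa\ge 2$ with
\begin{equation}\label{eq:kappa}
 \|\Delta_{\theta,s}(x,y,z)\|\le\kappa\max\{\|x\|,\|y\|,\|z\|\},
\end{equation}
for all $\theta$, $s$, $x$, $y$ and $z$. A \emph{copy} of $\theta$ is a tuple
$(\xi_1,\dots,\xi_m)\in\cO^m$ with $\xi_1\ne\xi_2$ and
$\Delta_{\theta,s}(\xi_1,\xi_2,\xi_s)=0$ for all $s$. We now apply Behrend's
method in $\cO$.

\begin{lemma}\label{lem:sphere}
For every sufficiently large real number $X$, there is a set
$S\subseteq\{\xi\in\cO:\|\xi\|\le X\}$ with $|S|\ge X^re^{-C\sqrt{\log X}}$
such that $S^m$ contains no copy of any member of $\Theta$.
\end{lemma}

\begin{proof}
Put $D=\lceil\sqrt{\log X}\,\rceil$, $b=\lfloor X^{1/D}/\kappa\rfloor$ and
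$Q=\kappa b$. For large $X$, we have
\begin{equation}\label{eq:b}
 X^{1/D}/(2\kappa)\le b\le e^{\sqrt{\log X}}
 \qquad\text{and}\qquad Q^D\le X .
\end{equation}
For $\eta_0,\dots,\eta_{D-1}\in\cO$ with $\|\eta_j\|<Q$ for all $j$, we have
\begin{equation}\label{eq:carry}
 \sum_{j=0}^{D-1}\eta_jQ^j=0\quad\Longrightarrow\quad
 \eta_0=\dots=\eta_{D-1}=0 .
\end{equation}
Indeed, the coordinates of the first nonzero $\eta_j$ would all be divisible by
$Q$.

A \emph{digit} is an element $\sum_iu_i\omega_i$ with integers $0\le u_i<b$.
There are $b^{rD}$ vectors $z=(z_0,\dots,z_{D-1})$ of digits. Put
$\xi(z)=\sum_jz_jQ^j$. The map $\xi$ is injective by \eqref{eq:carry}, and
$\|\xi(z)\|\le Q^D\le X$. We regard $z$ as a vector in $\CC^D$, with squared
length $|z|^2=\sum_j|z_j|^2$. If $z_j=\sum_iu_{ji}\omega_i$, then
\[
 |z|^2=\sum_{i,i'}\omega_i\overline{\omega_{i'}}\sum_{j}u_{ji}u_{ji'} .
\]
Each of the $r^2$ inner sums is an integer in $[0,Db^2)$. Hence some set $Z$ of
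at least $b^{rD}/(Db^2)^{r^2}$ digit vectors has constant length. Put
$S=\xi(Z)$. By \eqref{eq:b},
\[
 |S|\ \ge\ X^r(2\kappa)^{-rD}\bigl(De^{2\sqrt{\log X}}\bigr)^{-r^2}
 \ \ge\ X^re^{-C\sqrt{\log X}} .
\]

Suppose that $\bigl(\xi(z^{(1)}),\dots,\xi(z^{(m)})\bigr)$ is a copy of
$\theta\in\Theta$, where $z^{(1)},\dots,z^{(m)}\in Z$. For each $s$, linearity
gives
\[
 \sum_{j}\Delta_{\theta,s}\bigl(z^{(1)}_j,z^{(2)}_j,z^{(s)}_j\bigr)Q^j=0 .
\]
By \eqref{eq:kappa}, each coefficient $\eta_j$ of this sum satisfies
$\|\eta_j\|\le\kappa(b-1)<Q$. By \eqref{eq:carry}, all coefficients vanish.
Hence $z^{(s)}=z^{(1)}+\theta_su$ in $\CC^D$, where $u=z^{(2)}-z^{(1)}\ne 0$.
Write $z^{(1)}=y-\zeta u$, where $\zeta\in\CC$ and $y$ is orthogonal to $u$ in
the Hermitian inner product. Then
\[
 |z^{(s)}|^2=|y|^2+|\theta_s-\zeta|^2\,|u|^2 .
\]
The left-hand side does not depend on $s$. Thus the distinct numbers
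$\theta_1,\dots,\theta_m$ lie on a circle with centre $\zeta$. This contradicts
Lemma~\ref{lem:circle}.
\end{proof}

We use the prime ideal theorem of Landau \cite{Landau}. It states that the
number of prime ideals of $\cO$ of norm at most $Y$ is $(1+o(1))Y/\log Y$, as
$Y\to\infty$. At most $r\sqrt Y$ of these ideals have a norm that is not prime.
Hence, for all large $Y$, some prime ideal has as its norm a prime number in
$(Y/2,Y]$.

\begin{proposition}[Sets without configurations]\label{prop:field}
For every sufficiently large real number $Y$, there are a prime $p\in(Y/2,Y]$
and a set $S_p\subseteq\FF_p$ with $|S_p|\ge pe^{-C\sqrt{\log p}}$ such that no
configuration in $\FF_p$ has all its entries in $S_p$.
\end{proposition}

\begin{proof}
Choose a prime ideal $\fp$ whose norm is a prime $p\in(Y/2,Y]$. Then
$\cO/\fp=\FF_p$. Since $Y$ is large, Lemma~\ref{lem:reduction} applies to
$\fp$. The field norm of $\eta\in\cO$ is a form of degree $r$ in the
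coordinates of $\eta$. Its absolute value is therefore at most
$(\gamma\|\eta\|)^r$, for a constant $\gamma>0$. The field norm of a nonzero
element of $\fp$ is a nonzero multiple of $p$. With
$X=p^{1/r}/(2\gamma\kappa)$, it follows that
\begin{equation}\label{eq:small}
 \eta\in\fp\ \text{ and }\ \|\eta\|\le\kappa X\quad\Longrightarrow\quad\eta=0 .
\end{equation}
Let $S$ be the set given by Lemma~\ref{lem:sphere} for $X$, and let $S_p$ be
its image in $\FF_p$. Since $\kappa\ge 2$, \eqref{eq:small} shows that
reduction modulo $\fp$ is injective on $S$. Hence
$|S_p|=|S|\ge pe^{-C\sqrt{\log p}}$.

Suppose that the residues of $\xi_1,\dots,\xi_m\in S$ form a configuration. We
normalise it and apply Lemma~\ref{lem:reduction}. This gives $\theta\in\Theta$
with $\Delta_{\theta,s}(\xi_1,\xi_2,\xi_s)\in\fp$ for all $s$. By
\eqref{eq:kappa} and \eqref{eq:small}, these elements are zero. Thus
$(\xi_1,\dots,\xi_m)$ is a copy of $\theta$, contrary to the choice of $S$.
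\end{proof}

\section{Proofs of the Main Results}\label{sec:proofs}

\begin{restated}{Theorem}{thm:sets}[Independent sets]
Let $m\ge 3$ and $L\ge 1$ be integers. For every integer $N\ge 1$, there is an
$(m,L)$-independent set $A\subseteq\{0,\dots,N-1\}$ with
$|A|\ge N^{1/(m-2)}e^{-C\sqrt{\log N}}$.
\end{restated}

\begin{proof}
For bounded $N$, the set $\{0\}$ suffices if $C$ is large. Otherwise, let $p$
and $S_p$ be given by Proposition~\ref{prop:field} for $Y=N^{1/(m-2)}/(mL)$. We
may assume that $p>L$. Put $R=mLp$, so that $R^{m-2}\le N$. For $y\in\FF_p$,
let $[y]$ be its representative in $\{0,\dots,p-1\}$. Put
\[
 a(x)=\sum_{j=1}^{m-2}[x^j]\,R^{j-1},\qquad A=\{a(x):x\in S_p\}.
\]
Then $0\le a(x)<N$. The map $a$ is injective, because
$a(x)\equiv[x]\pmod R$. Hence $A$ has the required size.

Suppose that \eqref{eq:relation} holds with $a_s=a(x_s)$, where
$x_1,\dots,x_\ell\in S_p$ are distinct, $\ell\le m$ and $0<|c_s|\le L$. Then
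\[
 \sum_{j=1}^{m-2}\Bigl(\sum_{s=1}^{\ell}c_s[x_s^j]\Bigr)R^{j-1}=0 .
\]
Each inner sum has absolute value less than $R$, so each inner sum is zero.
Together with $\sum_sc_s=0$, this gives $\sum_sc_sx_s^j=0$ in $\FF_p$, for
$0\le j\le m-2$. If $\ell\le m-1$, then the first $\ell$ of these equations
have an invertible Vandermonde matrix. This forces $p$ to divide every $c_s$,
which is impossible. If $\ell=m$, then $(x_1,\dots,x_m)$ is a configuration,
which contradicts the choice of $S_p$.
\end{proof}

\begin{restated}{Theorem}{thm:codes}[Codes of constant distance]
Let $q\ge 2$ and $d\ge 4$ be integers. For every $n\ge 2$, the set
$\{0,\dots,q-1\}^n$ can be partitioned into at most $n^{d-3}e^{C\sqrt{\log n}}$
codes of minimum distance at least $d$. Consequently, $\rho(q,d)\le d-3$ and
$\rho(q,5)=2$.
\end{restated}

\begin{proof}
Put $m=d-1$ and $L=q-1$. By Theorem~\ref{thm:sets}, there is an integer
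$N\le n^{d-3}e^{C\sqrt{\log n}}$ such that $\{0,\dots,N-1\}$ includes an
$(m,L)$-independent set of $n$ elements $a_1,\dots,a_n$. We partition the words
$x$ according to the value of
\[
 \Bigl(\,\sum_{j=1}^{n}x_j\bmod(mL+1),\ \ \sum_{j=1}^{n}x_ja_j\bmod mLN\Bigr).
\]
There are at most $(mL+1)mLN$ classes. Suppose that distinct words $x$ and $y$
lie in one class and differ in at most $m$ coordinates. Put $c_j=x_j-y_j$. Then
$|c_j|\le L$, $|\sum_jc_j|\le mL$ and $|\sum_jc_ja_j|<mLN$. Hence both sums are
zero. The nonzero numbers $c_j$ give a solution to \eqref{eq:relation}, which
is impossible. Thus every class has minimum distance at least $d$. The largest
class gives $\rho(q,d)\le d-3$, and \eqref{eq:hamming} gives $\rho(q,5)\ge 2$.
\end{proof}

To obtain an invariant code, we mark one word in each orbit by a set of zero
entries. This device is standard in frame synchronisation \cite{Gilbert}.

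\begin{restated}{Theorem}{thm:invariant}[Semiregular groups]
Let $q\ge 2$ and $d\ge 4$ be integers. For all sufficiently large $n$ and every
semiregular group $G$ on $n$ coordinates,
$A_q^G(n,d)\ge q^nn^{-(d-3)}e^{-C\sqrt{\log n}}$. In particular,
$A_q^G(n,5)=q^n/n^{2+o(1)}$, uniformly in $G$.
\end{restated}

\begin{proof}
Put $\ell=\lceil\log_q|G|\rceil+\lceil\sqrt{\log n}\,\rceil$. Then
$\ell=O(\log n)$. We first choose a set $W$ of $\ell$ coordinates that contains
no four distinct coordinates of the form $i,gi,j,gj$ with $g\in G$. Suppose
that a set $W'$ of fewer than $\ell$ coordinates has this property. At most
$\ell^2$ elements $g$ satisfy $gW'\cap W'\ne\emptyset$, and they form a set that
is closed under inversion. The union of the corresponding sets $gW'$ has at
most $\ell^3<n$ elements. Any coordinate outside this union can be added to
$W'$. Hence $W$ exists.

Let $g\ne 1$, and consider the arcs $(i,gi)$ with both ends in $W$. Any two of
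them meet, and each coordinate lies on at most two of them. Hence there are at
most three such arcs, and $|W\cap gW|\le 3$.

Let $M$ be the set of words that are zero on $W$ and have at least $d$ nonzero
entries on $gW$, for every $g\ne 1$. Choose a word uniformly at random among
those that are zero on $W$. The probability that it has fewer than $d$ nonzero
entries on $gW$ is at most $d(q\ell)^dq^{-|gW\setminus W|}$. The sum of these
probabilities over all $g\ne 1$ is at most
\[
 |G|\,d(q\ell)^dq^{3-\ell}\ \le\ d(q\ell)^dq^{3-\sqrt{\log n}}=o(1).
\]
Hence $|M|\ge q^{n-\ell}/2$ for large $n$.

By Theorem~\ref{thm:codes}, the set $M$ includes a code $\cC_0$ of minimum
distance at least $d$ with $|\cC_0|\ge|M|n^{-(d-3)}e^{-C\sqrt{\log n}}$. Let
$x,y\in\cC_0$, possibly equal, and let $g\ne 1$. The word $gy$ is zero on $gW$,
whereas $x$ has at least $d$ nonzero entries there. Thus $x$ and $gy$ are at
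distance at least $d$. It follows that $\bigcup_{g\in G}g\cC_0$ is a free
$G$-invariant code of minimum distance at least $d$ and size $|G||\cC_0|$. The
lower bound follows, because $|G|q^{-\ell}\ge q^{-2-\sqrt{\log n}}$. For $d=5$,
the matching upper bound is \eqref{eq:hamming}.
\end{proof}

For packings, we need Theorem~\ref{thm:sets} in a finite group.

\begin{lemma}\label{lem:group}
Let $L\ge 1$ be an integer. Every group $\Gamma=\ZZ_{n_1}\times\ZZ_{n_2}$ has a
$(4,L)$-independent subset of size at least
$|\Gamma|^{1/2}e^{-C\sqrt{\log|\Gamma|}}$.
\end{lemma}

\begin{proof}
Put $b_i=\lceil n_i/(4L)\rceil$ and $N=b_1b_2$. Then
$|\Gamma|/(4L)^2\le N\le|\Gamma|$. The map $(u_1,u_2)\mapsto u_1+b_1u_2$ is a
bijection from $\{0,\dots,b_1-1\}\times\{0,\dots,b_2-1\}$ to $\{0,\dots,N-1\}$.
Let $A$ be the preimage of the set given by Theorem~\ref{thm:sets} for $m=4$,
and regard $A$ as a subset of $\Gamma$. Since $4L(b_i-1)<n_i$, a solution to
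\eqref{eq:relation} in $\Gamma$ is also a solution in $\ZZ^2$. Its image is a
solution in $\ZZ$, which is impossible.
\end{proof}

\begin{restated}{Theorem}{thm:girth}[$\ZZ_T$-invariant packings of girth five]
Let $k\ge 3$ be an integer. For all $\Lambda\ge k$ and $T\ge 1$, with
$v=\Lambda T$, there is a $\ZZ_T$-invariant group divisible $2$-$(v,k,1)$
packing of girth five on $V$ with at least $v^{3/2}e^{-C\sqrt{\log v}}$ blocks.
\end{restated}

\begin{proof}
Put $n_1=\lfloor\Lambda/k\rfloor$ and $\Gamma=\ZZ_{n_1}\times\ZZ_T$, so that
$|\Gamma|\ge v/(2k)$. We identify $\{0,\dots,k-1\}\times\Gamma$ with a subset
of $V$ by sending $(i,(u,\tau))$ to $(in_1+u,\tau)$, for $0\le u<n_1$. Let
$A\subseteq\Gamma$ be the $(4,2^k)$-independent set given by
Lemma~\ref{lem:group}. For $g\in\Gamma$ and $a\in A$, put
\[
 B(g,a)=\{(i,\,g+2^ia):0\le i<k\}.
\]
This family is $\ZZ_T$-invariant, and the points of each member have distinct
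first coordinates in $V$. We treat members with different indices $(g,a)$ as
different blocks, and we show that there is no cycle of length $2$, $3$ or $4$.
In particular, the $|\Gamma||A|$ blocks are then distinct sets, and the theorem
follows.

Suppose that points $(i_s,y_s)$ and blocks $B(g_s,a_s)$, for $s\in\ZZ_\ell$,
form a cycle with $2\le\ell\le 4$. Two distinct points of a block have
different values of $i$, so $i_s\ne i_{s+1}$. Two blocks with the same value of
$a$ and different values of $g$ are disjoint, so $a_s\ne a_{s+1}$. Put
$c_s=2^{i_{s+1}}-2^{i_s}$. Then $0<|c_s|<2^{k-1}$ and $y_{s+1}-y_s=c_sa_s$.
Summation around the cycle gives
\[
 \sum_sc_s=0,\qquad\sum_sc_sa_s=0 .
\]
Each element of $A$ occurs at most twice among the $a_s$. After equal elements
are collected, the coefficients have absolute value at most $2^k$. Since $A$ is
$(4,2^k)$-independent, all collected coefficients are zero. Hence every $a_s$
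occurs twice. This forces $\ell=4$, $a_1=a_3$, $a_2=a_4$ and $c_1+c_3=0$. The
last equation reads
\[
 2^{i_1}+2^{i_3}=2^{i_2}+2^{i_4}.
\]
It implies that $i_1=i_2$ or $i_1=i_4$, and both are impossible.
\end{proof}

\section{Applications}\label{sec:applications}

Table~\ref{tab:summary} compares our exponents with the counting bounds and
with the earlier results known to us.

\begin{table}[ht]
\centering
\footnotesize
\renewcommand{\arraystretch}{1.25}
\begin{tabular}{@{}>{\raggedright\arraybackslash}p{4.4cm}>{\raggedright\arraybackslash}p{2.6cm}>{\raggedright\arraybackslash}p{4.2cm}>{\raggedright\arraybackslash}p{2.6cm}@{}}
\toprule
Exponent & Counting bound & Earlier work & This paper\\
\midrule
$\rho(q,5)$ & at least $2$ &
$2$ for $q\le 4$ \cite{BCH,DumerZinoviev}\newline at most $7/3$ for all $q$ \cite{Dumer} &
$2$ for all $q$\\\addlinespace[4pt]
$\rho(q,d)$, for $d\ge 7$ and $q\ge d-1$ & at least $\lfloor(d-1)/2\rfloor$ &
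at most $d-3+\frac{1}{d-2}$ \cite{YekhaninDumer} &
at most $d-3$\\\addlinespace[4pt]
Number of blocks in a packing of girth five, as a power of $v$ & at most $3/2$ &
$3/2$ for $k\le 6$ \cite{HTT,LazebnikVerstraete} &
$3/2$ for all $k$\\
\bottomrule
\end{tabular}
\caption{Exponents for constant $q$, $d$ and $k$.}
\label{tab:summary}
\end{table}

\subsection{Constant-Weight and Constant-Composition Codes}

Theorem~\ref{thm:codes} partitions the whole space. It therefore gives a large
code inside every prescribed set of words, with no condition on the weight.

\begin{corollary}\label{cor:cw}
Let $q\ge 3$ be an integer. Then
\[
 A_q(n,5,w)=\binom{n}{w}(q-1)^w\Big/n^{2+o(1)}\qquad(n\to\infty),
\]
uniformly over all $w$ with $2\le w\le n$.
\end{corollary}

\begin{proof}
Let $J$ be the set of words of weight $w$, so that $|J|=\binom{n}{w}(q-1)^w$.
One of the codes in Theorem~\ref{thm:codes} contains at least
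$|J|n^{-2}e^{-C\sqrt{\log n}}$ words of $J$.

For the upper bound, let $\cC\subseteq J$ have minimum distance at least five.
Replacing two nonzero entries of a codeword by zeros gives $\binom{w}{2}$ words
of weight $w-2$, and no word arises from two codewords. This proves
\eqref{eq:johnson}, whose right-hand side equals
$|J|/\bigl((q-1)^2\binom{n-w+2}{2}\bigr)$. This is $O(|J|/n^2)$ for $w\le n/2$.
For $w>n/2$, we instead replace two nonzero entries by other nonzero symbols.
Each codeword gives at least $\binom{w}{2}$ words of $J$, and again no word
arises from two codewords. Hence $|\cC|\le|J|/\binom{w}{2}=O(|J|/n^2)$.
\end{proof}

A word has \emph{composition} $(w_0,\dots,w_{q-1})$ if each symbol $a$ occurs
in it exactly $w_a$ times.

\begin{corollary}\label{cor:cc}
Let $q\ge 2$ be an integer. The largest size of a code of length $n$ and
minimum distance at least five, all of whose words have composition
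$(w_0,\dots,w_{q-1})$, is
\[
 \frac{n!}{w_0!\cdots w_{q-1}!}\Big/n^{2+o(1)}\qquad(n\to\infty),
\]
uniformly over all compositions with $\max_aw_a\le n-2$.
\end{corollary}

\begin{proof}
Let $J$ be the set of words with the given composition. The lower bound again
follows from Theorem~\ref{thm:codes}. Let $a$ be a most frequent symbol. Choose
symbols $b,b'\ne a$, possibly equal, that occur in two different coordinates of
a word of $J$. Replacing one $b$ and one $b'$ by $a$ turns each word of $J$ into
the same number $\nu\ge 1$ of words. These words have a common composition. Let
$J'$ be the set of all words with that composition. Each word of $J'$ arises
from at least $\binom{w_a+2}{2}$ words of $J$, so
$\binom{w_a+2}{2}|J'|\le\nu|J|$. A code $\cC\subseteq J$ of minimum distance at
least five satisfies $\nu|\cC|\le|J'|$. Since $w_a\ge n/q$, we obtain
$|\cC|=O(|J|/n^2)$.
\end{proof}

\subsection{Hypergraphs of Girth Five and Quasi-Cyclic LDPC Codes}

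Theorem~\ref{thm:girth} with $T=1$, together with \eqref{eq:girth-upper},
proves the assertion of \cite{TimmonsVerstraete} that is discussed in
\cite{HTT}.

\begin{corollary}\label{cor:turan}
For every $k\ge 3$, the largest number of edges in a $k$-uniform hypergraph on
$v$ vertices with no cycle of length $2$, $3$ or $4$ is $v^{3/2-o(1)}$.
\end{corollary}

The other extreme, $\Lambda=k$, concerns low-density parity-check (LDPC) codes.
A quasi-cyclic LDPC code in the sense of \cite{Fossorier} has as its
parity-check matrix a $k\times\ell$ array of $T\times T$ circulant permutation
matrices. Its \emph{Tanner graph} is the bipartite graph that joins a row and a
column when their common entry is $1$. Let $T_k(\ell)$ be the least $T$ for
which some such array has a Tanner graph with no cycle of length less than ten.

\begin{corollary}\label{cor:ldpc}
For every $k\ge 3$, we have $T_k(\ell)=\ell^{2+o(1)}$ as $\ell\to\infty$.
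\end{corollary}

\begin{proof}
Regard the rows as points and the columns as blocks. The condition on the
Tanner graph says that the blocks have girth five. There are $kT$ points, and
each lies in $\ell$ blocks. Hence \eqref{eq:paths} gives
$kT>(k-1)^2\ell(\ell-1)$. For the upper bound, take $\Lambda=k$ in the proof of
Theorem~\ref{thm:girth}, so that $\Gamma=\ZZ_T$. For some
$T\le\ell^2e^{C\sqrt{\log\ell}}$, the set $A$ has at least $\ell$ elements. Keep
$\ell$ of them. For given $i$ and $a$, the incidences between the points $(i,y)$
and the blocks $B(g,a)$ form a circulant permutation matrix.
\end{proof}

\subsection{Generalised Sidon Sets}

Consider the equations $c_1a_1+\dots+c_4a_4=0$ with $c_1+\dots+c_4=0$ and
$|c_s|\le L$. A solution is \emph{trivial} if, for each value $a$, the
coefficients $c_s$ with $a_s=a$ have sum zero. A set $A\subseteq\ZZ_N$ is an
\emph{$L$-fold Sidon set} if all these equations have only trivial solutions in
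$A$. Lazebnik and Verstra\"ete \cite{LazebnikVerstraete} introduced these sets
and conjectured that their size can have order $\sqrt N$, for every $L$. See
also \cite{CillerueloTimmons}. We obtain the conjectured exponent.

\begin{corollary}\label{cor:sidon}
For every $L\ge 1$, the largest $L$-fold Sidon set in $\ZZ_N$ has size
$N^{1/2-o(1)}$.
\end{corollary}

\begin{proof}
Collecting equal elements in a solution shows that every $(4,4L)$-independent
set is an $L$-fold Sidon set. Hence Lemma~\ref{lem:group} gives the lower bound.
The nonzero differences of an $L$-fold Sidon set $A$ are distinct, so
$|A|(|A|-1)\le N-1$.
\end{proof}

\section{Concluding Remarks}

Our results determine exponents, and they do not determine constant factors. We
do not know whether the factor $e^{C\sqrt{\log n}}$ can be replaced by a
constant for $d=5$ and all $q$. The corresponding questions for packings of
girth five and for $L$-fold Sidon sets also remain open. For $d\ge 6$, our
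exponent $d-3$ exceeds the lower bound in \eqref{eq:hamming}. With one equation
fewer in \eqref{eq:moments}, the normalised configurations form curves, and
Lemma~\ref{lem:finite} no longer holds.

Finally, we answer the question at the end of \cite{Chee}. The argument is
independent of the preceding sections. Let $k>t\ge 2$, and let $G$ be an
arbitrary permutation group on $v$ points. Let $P_G(v,k,t)$ be the largest size
of a union of $G$-orbits of $k$-sets, each orbit of size $|G|$, that covers no
$t$-set twice. A $k$-set $B$ is \emph{$t$-separated} if $|B\cap gB|<t$ for all
$g\ne 1$. Let $\alpha=\alpha_{k,t}(G)$ be the mean of
$\sum_{g\ne 1}\binom{|B\cap gB|}{t}$ over all $k$-sets $B$. The proportion of
$k$-sets that are not $t$-separated is at most $\alpha$. Chee's general theorem
has a second hypothesis, on codegrees, and he asks whether $\alpha\to 0$ is
sufficient by itself. It is.

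\begin{proposition}\label{prop:alpha}
Let $k>t\ge 2$ be integers and let $\varepsilon>0$. For all sufficiently large
$v$ and every permutation group $G$ on $v$ points,
\[
 P_G(v,k,t)\ \ge\ \bigl(1-\varepsilon-C\alpha_{k,t}(G)\bigr)
 \binom{v}{t}\Big/\binom{k}{t}.
\]
\end{proposition}

\begin{proof}
Put $D=\binom{v-t}{k-t}$. By \cite[Proposition~11]{Chee}, there is
$\delta=\delta(k,t,\varepsilon)>0$ for which the following holds. Suppose that
$\cF$ is a $G$-invariant family of $t$-separated $k$-sets. Suppose also that,
whenever $U$ and $U'$ are $t$-sets in different orbits, at most $\delta D$
members of $\cF$ include both $U$ and an image of $U'$. Then
$P_G(v,k,t)\ge|\cF|/((1+\varepsilon)D)$.

Put $\eta=\delta/\bigl(2\binom{k}{t}\bigr)$. For $1\le j\le\min\{t,k-t\}$, call
a $(t-j)$-set $A$ \emph{heavy} if a single orbit contains at least a proportion
$\eta$ of the $t$-sets that include $A$. Let $\pi_j$ be the proportion of heavy
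$(t-j)$-sets. Choose pairwise disjoint sets $A$, $X$ and $X'$ of sizes $t-j$,
$j$ and $j$ uniformly at random, and extend their union to a random $k$-set
$B$. Then $B$ is uniformly distributed. Two independent random $j$-sets outside
$A$ meet with probability $O(1/v)$. Hence, given that $A$ is heavy, the
distinct sets $A\cup X$ and $A\cup X'$ lie in one orbit with probability at
least $\eta^2/2$, for large $v$. In that event, $B$ is not $t$-separated.
Therefore $\pi_j\le 2\alpha/\eta^2$.

Let $\cF$ be the family of $t$-separated $k$-sets with no heavy subset. This
family is $G$-invariant, and
\[
 |\cF|\ge\bigl(1-\alpha-2^{k+1}\alpha/\eta^2\bigr)\binom{v}{k}.
\]
Let $U$ and $U'$ be $t$-sets in different orbits. If $U$ has a heavy subset,
then no member of $\cF$ includes $U$. Suppose that $U$ has no heavy subset. An
image of $U'$ that lies with $U$ in a $k$-set meets $U$ in a set $A$ of size
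$t-j$, where $1\le j\le\min\{t,k-t\}$. For each such $A$, there are fewer than
$\eta\binom{v-t+j}{j}$ images of this kind. Each of them lies in a proportion
$\binom{k-t}{j}/\binom{v-t}{j}$ of the $D$ sets of size $k$ that include $U$.
Hence, for large $v$, the number of members of $\cF$ that include $U$ and an
image of $U'$ is at most
\[
 2\eta D\sum_j\binom{t}{j}\binom{k-t}{j}\ \le\ 2\eta D\binom{k}{t}=\delta D .
\]
The proposition follows, since $\binom{v}{k}/D=\binom{v}{t}/\binom{k}{t}$.
\end{proof}

\end{document}
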